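\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{co}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\title{Multiple Mixing for Actions of Linear and Elementary Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
In this paper, we study Rokhlin's multiple mixing problem for actions of countable groups. For a family of affine groups that includes the solvable Baumslag--Solitar groups $BS(1,n)$, $n\geq 2$, we construct, for every $k\geq 2$, an action that is mixing of order $2k-1$ but not of order $2k$. We then prove that every finitely generated linear or elementary amenable group that is not virtually cyclic has, for every $d\geq 2$, an action that is mixing of order $2^d-1$ but not of order $2^d$. Together with the recent solution of Rokhlin's problem for a single transformation, this settles the problem for both classes: mixing implies mixing of all orders if and only if the group is virtually cyclic.
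\end{abstract}

\section{Introduction}

Let $G$ be a countably infinite group and let $T=(T_g)_{g\in G}$ be a measure-preserving action of $G$ on a standard probability space $(X,\mu)$. We write $g_n\to\infty$ if the sequence $g_n$ eventually leaves every finite subset of $G$. A sequence of $k$-tuples $(g_{1,n},\ldots,g_{k,n})$ in $G$ is {\em separated} if $g_{i,n}^{-1}g_{j,n}\to\infty$ whenever $i\neq j$. Given $k\geq 2$, the action is {\em mixing of order $k$} if
\begin{equation}\label{mixing}
\lim_{n\to\infty}\mu\left(T_{g_{1,n}}A_1\cap\cdots\cap T_{g_{k,n}}A_k\right)=\mu(A_1)\cdots\mu(A_k)
\end{equation}
for all measurable sets $A_1,\ldots,A_k$ and all separated sequences. Mixing of order $2$ is simply called {\em mixing}. Taking $A_{k+1}=X$ shows that mixing of order $k+1$ implies mixing of order $k$.

Whether the converse holds for $G=\Z$ is a question going back to Rokhlin~\cite{rokhlin}, and the same question has been studied for many other groups (see, e.g.,~\cite{bz,ryzh}). Since the answer depends on the group, it leads to the following problem.

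\begin{prob}\label{prob}
For which infinite finitely generated groups $G$ is every mixing action of $G$ mixing of all orders?
\end{prob}

For $G=\Z$, a positive answer was obtained for rank-one transformations by Kalikow~\cite{kalikow} and for transformations with singular spectrum by Host~\cite{host}. The general case was proved in a recent preprint of OpenAI~\cite{openai}. Positive results are also known for a large class of Lie groups~\cite{mozes} and for $\Z^d$-actions by automorphisms of compact connected abelian groups~\cite{sw}.

In the negative direction, Ledrappier~\cite{led} found a mixing $\Z^2$-action that is not mixing of order $3$, and Einsiedler and Ward~\cite{ew} showed that every order of mixing occurs for $\Z^2$. Suitable free subgroups of $SL_2(\Z)$ act on the torus in a way that is mixing but not mixing of order $3$ (see~\cite{bhat,bg}). There are also counterexamples for direct sums of finite groups (compare~\cite{tikh}). All these examples pass to larger groups by co-induction. However, they say nothing about a group as simple as the Baumslag--Solitar group
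$$
BS(1,2)=\langle a,t\mid tat^{-1}=a^2\rangle,
$$
which is torsion-free and solvable and does not contain $\Z^2$. To our knowledge, Problem~\ref{prob} has been open for this group, and hence for the classes of solvable, linear and elementary amenable groups.

We solve Problem~\ref{prob} for these classes. The first step is a counterexample for the group $\Gamma_r$ generated by the maps $x\mapsto x+1$ and $x\mapsto rx$, where $r\neq 0,\pm1$ is rational; note that $\Gamma_2\cong BS(1,2)$. For every $k\geq 2$, we construct an action of $\Gamma_r$ that is mixing of order $2k-1$ but not of order $2k$. The failure of mixing comes from the fact that a $k\times k$ grid can be summed by rows or by columns. Mixing of the lower orders comes from the fact that three segments of very different lengths cannot form a triangle.

The second step is group-theoretic. We show that a finitely generated linear or elementary amenable group that is not virtually cyclic contains a non-abelian free group, $\Z^2$, some $\Gamma_r$, or an abelian torsion group of infinite rank. It follows that such a group has, for every $d\geq2$, an action that is mixing of order $2^d-1$ but not of order $2^d$ (Theorem~\ref{main}). Thus no finite order of mixing implies all the others. Combined with~\cite{openai}, which is used nowhere else, this shows that within these classes the answer to Problem~\ref{prob} is: exactly the virtually cyclic groups (Theorem~\ref{classification}). For finitely generated linear groups that are neither virtually cyclic nor virtually some $\Gamma_r$, we further show that every order of mixing occurs (Theorem~\ref{linear}). We do not solve Problem~\ref{prob} for arbitrary finitely generated groups; Remark~\ref{open} describes what is left.

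The paper is arranged in two parts. In Section~\ref{modules}, we express the order of mixing of an algebraic action in terms of its dual module. We then treat affine groups in Section~\ref{affine}, direct sums of finite groups in Section~\ref{sums}, and free groups and $\Z^2$ in Section~\ref{free}. The second part begins with the necessary facts from group theory in Section~\ref{facts}. The subgroup theorem is proved in Section~\ref{structure}, the classification follows in Section~\ref{answer}, and the refinement for linear groups is given in Section~\ref{allorders}.

\section{Multiple Mixing for Some Special Classes of Groups}

All the actions constructed in this section are actions by automorphisms of compact abelian groups. We begin by reducing (\ref{mixing}) to algebra.

\subsection{The Method of Dual Modules}\label{modules}

A general reference for this method is~\cite{schmidt}.

\bigskip
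\noindent{\em A. Separated Relations}
\medskip

Let $M$ be a countable $\Z[G]$-module and let $X_M$ be the compact group of characters of $M$, equipped with its Haar probability measure $\mu$. Then $G$ acts on $(X_M,\mu)$ by $(T_gx)(m)=x(g^{-1}m)$. We call this the {\em action dual to $M$}.

\begin{de}
A {\em separated relation of length $s\geq1$} in $M$ consists of nonzero elements $m_1,\ldots,m_s\in M$ and a separated sequence $(g_{1,n},\ldots,g_{s,n})$ such that
\begin{equation}\label{relation}
g_{1,n}m_1+\cdots+g_{s,n}m_s=0\qquad\mbox{for all } n.
\end{equation}
We denote by $\ell(M)$ the least length of a separated relation in $M$, and set $\ell(M)=\infty$ if there is none.
\end{de}

The following criterion is standard.

\begin{lem}\label{criterion}
The action dual to $M$ is mixing of order $k$ if and only if $k<\ell(M)$.
\end{lem}

\begin{proof}
Put $\chi_m(x)=x(m)$, so that $\chi_m\circ T_g^{-1}=\chi_{gm}$. Both the indicator functions and the functions $\chi_m$ span dense subspaces of $L^k(\mu)$. By H\"older's inequality, mixing of order $k$ is therefore equivalent to
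$$
\int\chi_{g_{1,n}m_1+\cdots+g_{k,n}m_k}\,d\mu\longrightarrow\prod_{i=1}^k\int\chi_{m_i}\,d\mu
$$
for all $m_1,\ldots,m_k\in M$ and all separated sequences. The integral of $\chi_m$ is $1$ if $m=0$ and is $0$ otherwise. So the convergence fails exactly when the $m_i$ are not all zero and $\sum_i g_{i,n}m_i=0$ for infinitely many $n$. After deleting the zero terms and passing to a subsequence, this gives a separated relation of length at most $k$. Conversely, a separated relation of length $s\leq k$ rules out mixing of order $s$, and hence of order $k$.
\end{proof}

\noindent{\em B. Passing to a Larger Group}
\medskip

The next lemma shows that co-induction preserves the exact order of mixing of these actions.

\begin{lem}\label{induction}
Let $H$ be an infinite subgroup of $G$, let $N$ be a countable $\Z[H]$-module, and let $M=\Z[G]\otimes_{\Z[H]}N$. Then $\ell(M)=\ell(N)$.
\end{lem}

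\begin{proof}
Since $N$ is an $H$-submodule of $M$, we have $\ell(M)\leq\ell(N)$.

For the other inequality, consider a separated relation (\ref{relation}) in $M$. Multiplying by $g_{1,n}^{-1}$, we may assume that $g_{1,n}=1$. We have $M=\bigoplus_c cN$, where $c$ runs over a set of representatives of $G/H$. Choose a finite set $C$ of these representatives such that
$$
m_i=\sum_{c\in C}c\,m_{i,c},\qquad m_{i,c}\in N,
$$
for all $i$, and fix $c_1\in C$ with $m_{1,c_1}\neq0$.

For given $i$ and $n$, there is at most one $c\in C$ with $g_{i,n}c\in c_1H$. After passing to a subsequence, the set $I$ of indices $i$ for which such a $c$ exists is independent of $n$, and so is the element $c=c_i$ for each $i\in I$. Note that $1\in I$. Put $h_{i,n}=c_1^{-1}g_{i,n}c_i\in H$. The component of (\ref{relation}) in $c_1N$ gives
$$
\sum_{i\in I}h_{i,n}m_{i,c_i}=0.
$$
Moreover, $h_{i,n}^{-1}h_{j,n}=c_i^{-1}g_{i,n}^{-1}g_{j,n}c_j\to\infty$ for $i\neq j$. Deleting the zero terms leaves a separated relation in $N$ of length at most $s$.
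\end{proof}

\subsection{Construction for Affine Groups}\label{affine}

Fix a rational number $r\neq0,\pm1$, and let
$$
A_r=\Z[r,r^{-1}],\qquad \Gamma_r=\{x\mapsto r^ex+b:\ e\in\Z,\ b\in A_r\}\cong A_r\rtimes\Z.
$$
Since $\Gamma_r=\Gamma_{1/r}$, we may assume that $|r|>1$. For $k\geq2$, let $M_k$ be the group of finitely supported functions $f:A_r\to\Z$ such that
\begin{equation}\label{moments}
\sum_{x\in A_r}f(x)P(x)=0\quad\mbox{for every polynomial $P$ of degree at most $k-2$.}
\end{equation}
An affine substitution preserves the degree of a polynomial, so $M_k$ is a $\Z[\Gamma_r]$-module under $(gf)(x)=f(g^{-1}x)$. By Lagrange interpolation, the support of a nonzero element of $M_k$ has at least $k$ points.

\begin{thm}\label{thm-affine}
For every $k\geq2$, we have $\ell(M_k)=2k$.
\end{thm}

\begin{proof}
We first exhibit a separated relation of length $2k$. Let $\delta_x$ be the indicator function of the point $x$, and put
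$$
c_i=(-1)^i\binom{k-1}{i},\qquad f=\sum_{i=0}^{k-1}c_i\delta_i.
$$
The $(k-1)$-th finite difference of a polynomial of degree at most $k-2$ vanishes, so $f\in M_k$. For $0\leq i,j\leq k-1$, define elements of $\Gamma_r$ by
$$
u_{j,n}(x)=x+jr^n,\qquad v_{i,n}(x)=r^nx+i.
$$
Then
\begin{equation}\label{grid}
\sum_{j=0}^{k-1}u_{j,n}(c_jf)=\sum_{i,j=0}^{k-1}c_ic_j\,\delta_{i+jr^n}=\sum_{i=0}^{k-1}v_{i,n}(c_if).
\end{equation}
The element $u_{j,n}^{-1}u_{j',n}$ is the translation by $(j'-j)r^n$, the element $v_{i,n}^{-1}v_{i',n}$ is the translation by $(i'-i)r^{-n}$, and $u_{j,n}^{-1}v_{i,n}$ has slope $r^n$. For $j\neq j'$ and $i\neq i'$, each of these takes distinct values for distinct $n$, and so tends to infinity in the discrete group $\Gamma_r$. Hence (\ref{grid}) is a separated relation, and $\ell(M_k)\leq2k$.

Now let $\sum_{i=1}^s g_{i,n}f_i=0$ be any separated relation in $M_k$. Let $F$ be the union of the supports of $f_1,\ldots,f_s$, and let $d_{\min}$ and $d_{\max}$ be the smallest and largest distances between distinct points of $F$. Choose a positive integer $B$ such that
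\begin{equation}\label{B}
|r|^Bd_{\min}>2d_{\max}.
\end{equation}
An affine map is determined by its slope and its value at one point. Therefore the set
$$
E=\{g\in\Gamma_r:\ gF\cap F\neq\emptyset \mbox{ and $g$ has slope $r^e$ with } |e|\leq B\}
$$
is finite. Fix $n$ so large that $g_{i,n}^{-1}g_{j,n}\notin E$ for all $i\neq j$. Let $r^{e_i}$ be the slope of $g_{i,n}$ and let $L_i$ be the support of $g_{i,n}f_i$. By the choice of $n$,
\begin{equation}\label{scales}
i\neq j\ \mbox{ and }\ L_i\cap L_j\neq\emptyset\quad\Longrightarrow\quad |e_i-e_j|>B.
\end{equation}
Also, the distance between two distinct points of $L_i$ lies between $|r|^{e_i}d_{\min}$ and $|r|^{e_i}d_{\max}$. We claim that the sets $L_i$ have the following properties:
\begin{enumerate}
\item[$(a)$] each $L_i$ has at least $k$ points, and each of them lies in some $L_j$ with $j\neq i$;
\item[$(b)$] if $i\neq j$, then $L_i$ and $L_j$ have at most one common point;
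\item[$(c)$] there are no distinct indices $i,j,l$ and distinct points $x,y,z$ such that $x,y\in L_i$, $y,z\in L_j$ and $z,x\in L_l$.
\end{enumerate}
Property $(a)$ holds because the functions $g_{i,n}f_i$ are nonzero elements of $M_k$ with sum zero. If $(b)$ failed, say with $e_i\geq e_j$, we would have $|r|^{e_i}d_{\min}\leq|r|^{e_j}d_{\max}$, contrary to (\ref{B}) and (\ref{scales}). If $(c)$ failed, the three sets would intersect pairwise. By symmetry we may take $e_i$ to be the largest of the three exponents, and then (\ref{B}) and (\ref{scales}) give
$$
|x-y|\geq|r|^{e_i}d_{\min}>2|r|^{e_i-B}d_{\max}\geq|y-z|+|z-x|,
$$
which contradicts the triangle inequality.

By $(a)$, after relabelling, there is a point $x\in L_1\cap L_2$. By $(a)$ and $(b)$, the set $Y=(L_1\cup L_2)\setminus\{x\}$ has at least $2k-2$ points, and each $y\in Y$ lies in some $L_{j(y)}$ with $j(y)\notin\{1,2\}$. Let $y,z\in Y$ be distinct. If both lie in $L_1$ or both lie in $L_2$, then $j(y)\neq j(z)$ by $(b)$. Otherwise $j(y)\neq j(z)$ by $(c)$. Thus $y\mapsto j(y)$ is injective, and $s\geq2+(2k-2)=2k$.
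\end{proof}

\begin{example}
Take $r=2$ and $k=2$. Attach independent uniform elements of $\mathbb{R}/\Z$ to the dyadic rationals, and retain only their differences. The resulting action of $BS(1,2)$ on $(\mathbb{R}/\Z)^{\Z[1/2]}/(\mathbb{R}/\Z)$ is dual to $M_2$, so it is mixing of order $3$ but not of order $4$. Quotients of Bernoulli shifts by the constants are familiar from the work of Ornstein and Weiss~\cite{ow} and Popa~\cite{popa}. Here the action is not even mixing before the quotient is taken, since each coordinate has an infinite stabilizer.
\end{example}

\subsection{Construction for Direct Sums of Finite Groups}\label{sums}

For torsion groups we use tensor products of linear codes. The following lemma is stated so that the summands may have different orders, which will be needed for elementary amenable groups.

\begin{lem}\label{tensor}
Let $s\geq3$, let $K$ be a finite field, and let $H=\bigoplus_{n\geq1}H_n$ with each $H_n$ finite. Suppose that for each $n$ there are a finite-dimensional $K[H_n]$-module $V_n$ and a vector $v_n\in V_n$ such that any $s-1$ members of the family $(hv_n)_{h\in H_n}$ are linearly independent, while some $s$ members are linearly dependent. Then there is a countable $\Z[H]$-module $M$ with $\ell(M)=s$.
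\end{lem}

\begin{proof}
Let $M$ be the direct limit of the spaces $V_1\otimes\cdots\otimes V_N$ under the injections $w\mapsto w\otimes v_{N+1}$, with $H_n$ acting on the $n$-th factor. Put $v=v_1\otimes v_2\otimes\cdots\in M$.

For each $n$ there are distinct $h_{1,n},\ldots,h_{s,n}\in H_n$ and nonzero $\lambda_{1,n},\ldots,\lambda_{s,n}\in K$ with $\sum_i\lambda_{i,n}h_{i,n}v_n=0$. Since $K$ is finite, the coefficients $\lambda_{i,n}=\lambda_i$ are constant along a subsequence. Along it, $\sum_ih_{i,n}(\lambda_iv)=0$ is a separated relation of length $s$.

Suppose now that there is a separated relation of length $t<s$, with elements $m_1,\ldots,m_t$. Choose $N$ such that all $m_i$ lie in $V_1\otimes\cdots\otimes V_N$. As $H_1\oplus\cdots\oplus H_N$ is finite, some term of the separated sequence gives an equation $\sum_ig_im_i=0$ in which the projections of $g_1,\ldots,g_t$ to $\bigoplus_{n>N}H_n$ are distinct. Write $g_i(n)$ for the $n$-th coordinate of $g_i$, and choose $N'$ such that $g_i(n)=1$ for all $i$ and all $n>N'$. For $N<n\leq N'$, the independence assumption provides a linear functional $\varphi_n$ on $V_n$ such that
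$$
\varphi_n(g_i(n)v_n)=\begin{cases}1&\mbox{if } g_i(n)=g_1(n),\\ 0&\mbox{otherwise.}\end{cases}
$$
Applying $\mathrm{id}\otimes\varphi_{N+1}\otimes\cdots\otimes\varphi_{N'}$ to the equation kills every term except the first, and sends the first to a translate of $m_1$. Hence $m_1=0$, a contradiction.
\end{proof}

Recall that a group has {\em finite rank} if there is a $\rho$ such that each of its finitely generated subgroups can be generated by $\rho$ elements. An abelian torsion group has infinite rank exactly when, for every $d$, it contains $(\Z/p\Z)^d$ for some prime $p$.

\begin{thm}\label{thm-torsion}
Let $A$ be a countable abelian torsion group.
\begin{enumerate}
\item[(1)] If $A$ has infinite rank, then for every $d\geq2$ there is a countable $\Z[A]$-module $M$ with $\ell(M)=2^d$.
\item[(2)] If $A$ is an infinite elementary abelian $p$-group, then for every $s\geq3$ there is a countable $\Z[A]$-module $M$ with $\ell(M)=s$.
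\end{enumerate}
\end{thm}

\begin{proof}
(1) Either $A$ contains an infinite elementary abelian subgroup, or it contains $(\Z/p\Z)^d$ for infinitely many primes $p$. In both cases it contains $H=\bigoplus_nH_n$ with $H_n=(\Z/p_n\Z)^d$ for some primes $p_n$. By Lemma~\ref{induction}, it suffices to treat $H$.

Let $I_n$ be the space of functions $H_n\to\F_2$ whose sum along every axis-parallel line is zero. It is invariant under translations. A nonzero element of $I_n$ is nonzero on at least two of the slices obtained by fixing the last coordinate, and each slice satisfies the same condition in dimension $d-1$. By induction, its support has at least $2^d$ points. The indicator function of $\{0,1\}^d$ attains this bound. So Lemma~\ref{tensor} applies with $K=\F_2$, $s=2^d$, $V_n=\F_2[H_n]/I_n$, and $v_n$ the class of the indicator function of the identity.

(2) Choose a finite field $K$ of characteristic $p$ with $|K|\geq s$, and write $A=\bigoplus_nH_n$ with $H_n=(K,+)$. Let $V_n$ be the dual of the space of polynomials over $K$ of degree at most $s-2$, with $H_n$ acting by translation, and let $v_n$ be evaluation at $0$. The translates of $v_n$ are the evaluations at the points of $K$. Any $s-1$ of them are independent, and any $s$ of them are dependent because $\dim V_n=s-1$. Lemma~\ref{tensor} applies again.
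\end{proof}

\subsection{Free Groups and $\Z^2$}\label{free}

For $\Z^2$, what we need is the following result of Einsiedler and Ward, restated by means of Lemma~\ref{criterion}.

\begin{thm}\label{thm-z2}\textnormal{\cite{ew}}
For every $s\geq3$, there is a countable $\Z[\Z^2]$-module $M$ with $\ell(M)=s$.
\end{thm}

For free groups we obtain every order of mixing by placing parity checks along a tree.

\begin{thm}\label{thm-free}
Let $G$ be a countable non-abelian free group. For every $s\geq3$, there is a countable $\Z[G]$-module $M$ with $\ell(M)=s$.
\end{thm}

\begin{proof}
By Lemma~\ref{induction}, we may replace $G$ by a free subgroup with basis $\{a_{n,i}:n\geq1,\ 1\leq i\leq s-1\}$. Put $a_{n,0}=1$. We call the elements of $G$ {\em points} and the sets $\{ga_{n,0},\ldots,ga_{n,s-1}\}$ {\em blocks}. Let $W\subset\F_2[G]$ be the span of the indicator functions of the blocks, and let $M=\F_2[G]/W$.

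Each block is the vertex set of a star in the Cayley tree of $G$, and these stars partition the edges of that tree. Hence the bipartite incidence graph $\mathcal{T}$ of points and blocks is a tree. We will use the following observation.
\begin{enumerate}
\item[$(*)$] In a bipartite tree of points and blocks in which every block has degree $s$, any finite nonempty set of blocks covers at least $s$ points exactly once.
\end{enumerate}
Indeed, these blocks and their points span a finite forest. It has a vertex of degree $s$, so it has at least $s$ leaves, and all its leaves are points.

By $(*)$, the class $m\in M$ of the identity element of $G$ is nonzero. Thus $\sum_{i=0}^{s-1}a_{n,i}m=0$ is a separated relation of length $s$.

Suppose that there is a separated relation of length $t<s$, and let $f_1,\ldots,f_t\in\F_2[G]\setminus W$ represent its elements. Choose a finite subtree $\mathcal{S}$ of $\mathcal{T}$ that contains the supports of all $f_i$ and contains all the points of each of its blocks. Some term of the separated sequence gives $g_1,\ldots,g_t$ such that the trees $g_i\mathcal{S}$ are disjoint and $\sum_ig_if_i$ is the sum of the indicator functions of a finite set $\mathcal{B}$ of blocks.

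Let $\mathcal{B}'$ be the set of blocks in $\mathcal{B}$ that are not vertices of any $g_i\mathcal{S}$. Contract each $g_i\mathcal{S}$ to a single point. The result is again a bipartite tree, and every remaining block still has degree $s$, since it has at most one neighbour in each $g_i\mathcal{S}$. If $\mathcal{B}'$ were nonempty, then by $(*)$ and $t<s$ it would cover some uncontracted point exactly once. That point would belong to the support of $\sum_ig_if_i$ but to no $g_i\mathcal{S}$, which is impossible. So $\mathcal{B}'$ is empty. Restricting to $g_1\mathcal{S}$, we find that $g_1f_1\in W$, a contradiction.
\end{proof}

\section{Multiple Mixing for Linear and Elementary Amenable Groups: An Answer to Problem~\ref{prob}}

In this section, we show that the groups treated above account for all linear and elementary amenable groups, apart from those whose finitely generated subgroups are virtually cyclic. Throughout, finite groups count as virtually cyclic, and a group is {\em locally virtually cyclic} if all its finitely generated subgroups are virtually cyclic. A group is {\em linear} if it embeds in $GL_n(K)$ for some $n$ and some field $K$.

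\begin{de}
A group is {\em narrow} if it contains no non-abelian free group, no copy of $\Z^2$, no copy of $\Gamma_r$ for rational $r\neq0,\pm1$, and no abelian torsion group of infinite rank.
\end{de}

Subgroups of narrow groups are narrow. The results of the previous section combine as follows.

\begin{co}\label{notnarrow}
Let $G$ be a countable group that is not narrow. Then for every $d\geq2$, $G$ has an action by automorphisms of a compact abelian group that is mixing of order $2^d-1$ but not of order $2^d$.
\end{co}

\begin{proof}
By Theorem~\ref{thm-affine} with $k=2^{d-1}$, or by one of Theorems~\ref{thm-torsion}, \ref{thm-z2} and~\ref{thm-free}, some subgroup of $G$ has a module $N$ with $\ell(N)=2^d$. Now apply Lemmas~\ref{induction} and~\ref{criterion}.
\end{proof}

\subsection{Some Facts from Group Theory}\label{facts}

The {\em elementary amenable} groups form the smallest class that contains the finite and the abelian groups and is closed under subgroups, quotients, extensions and directed unions. In particular, all virtually solvable groups are elementary amenable. We use the following description, which is immediate from Lemma 3.1 of~\cite{klm}.

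\begin{thm}\label{klm}\textnormal{\cite{klm}}
Let $\mathcal{C}$ be a class of groups that contains the trivial group, is closed under directed unions, and contains $G$ whenever it contains a normal subgroup $N$ with $G/N$ finite or infinite cyclic. Then $\mathcal{C}$ contains every elementary amenable group.
\end{thm}

We also need two results on locally finite groups. The first is due to Shunkov~\cite{shunkov} and the second to Myagkova; see~\cite{dks} for both.

\begin{thm}\label{shunkov}\textnormal{\cite{shunkov,dks}}
\begin{enumerate}
\item[(1)] A locally finite group whose abelian subgroups all have finite rank has finite rank, and has a locally solvable subgroup of finite index.
\item[(2)] A locally finite $p$-group of finite rank has a subgroup of finite index that is a direct product of finitely many Pr\"ufer $p$-groups.
\end{enumerate}
\end{thm}

\begin{lem}\label{series}
Let $L$ be a narrow locally finite group. Then there is an increasing transfinite sequence $(L_\alpha)$ of characteristic subgroups of $L$, starting with $L_0=1$ and ending with $L$, such that every $L_{\alpha+1}/L_\alpha$ is finite and $L_\alpha=\bigcup_{\beta<\alpha}L_\beta$ for limit ordinals $\alpha$.
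\end{lem}

\begin{proof}
By Theorem~\ref{shunkov}(1), $L$ has finite rank, and so do its quotients. By transfinite recursion, it suffices to show that an infinite locally finite group $Q$ of finite rank $\rho$ has a nontrivial finite characteristic subgroup.

The product $S$ of all normal locally solvable subgroups of $Q$ is characteristic, and it is locally solvable because $Q$ is locally finite. By Theorem~\ref{shunkov}(1), it has finite index, so $S\neq1$. The chief factors of a finite subgroup $F$ of $S$ are vector spaces of dimension at most $\rho$. By Zassenhaus's theorem (see~\cite{robinson}), solvable linear groups of degree at most $\rho$ have derived length at most some $n=n(\rho)$. Thus the derived subgroup $F^{(n)}$ centralizes every chief factor of $F$, and is therefore nilpotent. It follows that $S^{(n)}$ is locally nilpotent. If $S^{(n)}=1$, the last nontrivial term of the derived series of $S$ is abelian. In either case, $Q$ has a nontrivial characteristic locally nilpotent subgroup.

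This subgroup is the direct product of its primary components, so $Q$ has a nontrivial characteristic $p$-subgroup $P$. If $P$ is finite, we are done. Otherwise, the subgroup of $P$ given by Theorem~\ref{shunkov}(2) is nontrivial and divisible. It is characteristic, being the smallest subgroup of finite index in $P$, and its elements of order dividing $p$ form the required finite subgroup.
\end{proof}

\subsection{Structure of Narrow Groups}\label{structure}

The aim of this subsection is the following proposition.

\begin{pr}\label{narrow}
A narrow group that is linear or elementary amenable is locally virtually cyclic.
\end{pr}

In view of Theorem~\ref{klm}, the main task is to understand extensions with infinite cyclic quotient. The next two lemmas treat a periodic and a non-periodic kernel, respectively.

\begin{lem}\label{periodic}
Let $G$ be a finitely generated narrow group with a locally finite normal subgroup $N$ such that $G/N\cong\Z$. Then $N$ is finite.
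\end{lem}

\begin{proof}
Let $(N_\alpha)$ be the sequence given by Lemma~\ref{series}; its terms are normal in $G$. Let $\alpha$ be the least ordinal such that $N/N_\alpha$ is finite. Since consecutive quotients are finite, $\alpha$ is not a successor. The group $G/N_\alpha$ is virtually cyclic, hence finitely presented. As $G$ is finitely generated, $N_\alpha$ is the normal closure in $G$ of a finite set. If $\alpha$ were a limit ordinal, this set would lie in some $N_\beta$ with $\beta<\alpha$, and then $N_\beta=N_\alpha$, contrary to minimality. Therefore $\alpha=0$.
\end{proof}

In the non-periodic case it is not enough to find $\Gamma_r$ as a quotient of a subgroup, because an action with an infinite kernel is not mixing. The next proof finds it as a subgroup.

\begin{lem}\label{nonperiodic}
Let $G=N\rtimes\langle t\rangle$, where $t$ has infinite order and $N$ is locally virtually cyclic. If $N$ has an element of infinite order, then $G$ is not narrow.
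\end{lem}

\begin{proof}
Suppose that $G$ is narrow, and let $a\in N$ have infinite order. The elements $a$ and $tat^{-1}$ generate a virtually cyclic group, so
\begin{equation}\label{bs}
ta^pt^{-1}=a^q
\end{equation}
for some nonzero integers $p$ and $q$. Replacing $a$ by a power, we may assume that $p$ and $q$ are coprime. If $q/p=\pm1$, then $a$ and $t^2$ generate $\Z^2$. Hence $r=q/p\neq\pm1$.

Put $a_i=t^iat^{-i}$, $B=\langle a_i:i\in\Z\rangle\leq N$ and $H=\langle a,t\rangle=B\rtimes\langle t\rangle$. Any finitely many $a_i$ generate a virtually cyclic group. In it, the intersection of the corresponding subgroups $\langle a_i\rangle$ is central and has finite index, so its commutator subgroup is finite by Schur's theorem (see~\cite{robinson}). Therefore $D=[B,B]$ is locally finite. Let $(D_\alpha)$ be the sequence given by Lemma~\ref{series} for $D$. Its terms are normal in $H$.

We claim that if $b\in B$ satisfies $tb^pt^{-1}=b^q$, then $b$ commutes with $b'=tbt^{-1}$. To see this, note first that
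$$
z=b^q=(b')^p
$$
commutes with both $b$ and $b'$, and hence with $c=[b,b']\in D$. Suppose that $c\neq1$. The least ordinal $\alpha$ with $c\in D_\alpha$ is a successor, say $\alpha=\beta+1$. Then $c$ has a nontrivial image $\bar c$ in the finite group $V=D_{\beta+1}/D_\beta$, on which $H$ acts by conjugation.

The automorphisms of $V$ induced by $b$ and $b'$ are conjugate, so they have the same order $e$. The automorphism induced by $z$ then has order
$$
\frac{e}{\gcd(e,q)}=\frac{e}{\gcd(e,p)}.
$$
Since $p$ and $q$ are coprime, $\gcd(e,p)=\gcd(e,q)=1$. Thus $b$ and $b'$ act on $V$ as powers of $z$, and so they fix $\bar c$. In other words, the commutator of $b$ and $b'$ commutes with both of them in $H/D_\beta$. In that quotient we therefore have
$$
\bar c^{\,q}=[b^q,b']=1,\qquad \bar c^{\,p}=[b,(b')^p]=1.
$$
This forces $\bar c=1$, a contradiction, and the claim is proved.

Now choose integers $u,v$ with $up+vq=1$. For $b$ as in the claim, put $b^*=b^u(b')^v\in B$. Since $b$ and $b'$ commute and $b^q=(b')^p$, we get
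$$
(b^*)^p=b,\qquad (b^*)^q=b'.
$$
Hence $\langle b,tbt^{-1}\rangle=\langle b^*\rangle$, and $b^*$ again satisfies $t(b^*)^pt^{-1}=(b^*)^q$. By (\ref{bs}), we may thus define $b_0=a$ and $b_{j+1}=b_j^*$. Induction on $j$ gives
$$
\langle a_0,\ldots,a_j\rangle=\langle b_j\rangle\qquad\mbox{for all } j\geq0.
$$
Conjugating by powers of $t$, we see that $B$ is a directed union of infinite cyclic groups. So it embeds in $\Q$ with $a\mapsto1$. As $a_{i+1}^p=a_i^q$, this embedding sends $a_i$ to $r^i$. It identifies $B$ with $A_r$ and conjugation by $t$ with multiplication by $r$. Therefore $H\cong\Gamma_r$, contrary to the assumption that $G$ is narrow.
\end{proof}

\noindent\textbf{Proof of Proposition~\ref{narrow}:}
Let $\mathcal{C}$ be the class of groups that are either locally virtually cyclic or not narrow. It contains the trivial group, and it is closed under directed unions because subgroups of narrow groups are narrow.

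Let $G$ be a narrow group with a normal subgroup $N\in\mathcal{C}$ such that $G/N$ is finite or infinite cyclic. Then $N$ is locally virtually cyclic. Let $H$ be a finitely generated subgroup of $G$. If $H\cap N$ has finite index in $H$, it is finitely generated, so $H$ is virtually cyclic. Otherwise $H=(H\cap N)\rtimes\Z$. By Lemma~\ref{nonperiodic}, the group $H\cap N$ is periodic, and hence locally finite. By Lemma~\ref{periodic}, it is finite, so $H$ is again virtually cyclic. Thus $G\in\mathcal{C}$, and Theorem~\ref{klm} proves the proposition for elementary amenable groups.

Finally, the Tits alternative~\cite{tits} states that a finitely generated linear group, over any field, either contains a non-abelian free group or is virtually solvable. Every finitely generated subgroup of a narrow linear group is therefore elementary amenable, and hence virtually cyclic.
\qed

\subsection{Groups for Which Mixing Implies Multiple Mixing}\label{answer}

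We can now prove the main results.

\begin{thm}\label{main}
Let $G$ be a countable group that is linear or elementary amenable, and that is not locally virtually cyclic. Then for every $d\geq2$, $G$ has an action by automorphisms of a compact abelian group that is mixing of order $2^d-1$ but not of order $2^d$.
\end{thm}

\begin{proof}
By Proposition~\ref{narrow}, $G$ is not narrow, so Corollary~\ref{notnarrow} applies.
\end{proof}

The positive direction rests on the solution of Rokhlin's problem for $\Z$.

\begin{thm}\label{z}\textnormal{\cite{openai}}
Every invertible mixing probability-preserving transformation is mixing of all orders.
\end{thm}

\begin{thm}\label{classification}
Let $G$ be an infinite finitely generated group that is linear or elementary amenable. The following statements are equivalent:
\begin{enumerate}
\item[(A)] $G$ is virtually cyclic;
\item[(B)] every mixing action of $G$ is mixing of all orders;
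\item[(C)] every mixing action of $G$ is mixing of order $4$;
\item[(D)] there is a $k\geq2$ such that every action of $G$ that is mixing of order $k$ is mixing of all orders.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly $(B)$ implies $(C)$ and $(D)$. If $(A)$ fails, then Theorem~\ref{main} with $d=2$ shows that $(C)$ fails, and the same theorem with $2^d>k$ shows that $(D)$ fails.

It remains to prove that $(A)$ implies $(B)$. Let $Z$ be an infinite cyclic subgroup of finite index in $G$, and let $T$ be a mixing action of $G$. Its restriction to $Z$ is mixing, and hence mixing of all orders by Theorem~\ref{z}. Every subsequence of a separated sequence has a further subsequence along which $g_{i,n}=z_{i,n}c_i$, with $z_{i,n}\in Z$ and $c_i$ independent of $n$. The sequence $(z_{1,n},\ldots,z_{k,n})$ is separated, because $z_{i,n}^{-1}z_{j,n}=c_ig_{i,n}^{-1}g_{j,n}c_j^{-1}$. Along this subsequence,
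$$
\mu\Big(\bigcap_{i=1}^kT_{g_{i,n}}A_i\Big)=\mu\Big(\bigcap_{i=1}^kT_{z_{i,n}}(T_{c_i}A_i)\Big)\longrightarrow\prod_{i=1}^k\mu(A_i).
$$
This proves (\ref{mixing}).
\end{proof}

\begin{rem}
The actions in Theorem~\ref{main} can be made essentially free, without changing their order of mixing, by taking the product with the Bernoulli shift on $(\mathbb{R}/\Z)^G$. Also, linearity was used only through the Tits alternative. Hence Theorem~\ref{classification} holds for every infinite finitely generated group that contains a non-abelian free group or is elementary amenable. This includes, for instance, all infinite word-hyperbolic groups.
\end{rem}

\subsection{Exact Orders of Mixing for Linear Groups}\label{allorders}

For linear groups, the groups $\Gamma_r$ are the only reason why order $4$, rather than order $3$, appears in Theorem~\ref{classification}.

\begin{thm}\label{linear}
Let $G$ be a finitely generated linear group that is not virtually cyclic. For every even $s\geq4$, $G$ has an action that is mixing of order $s-1$ but not of order $s$. If no subgroup of finite index in $G$ is isomorphic to some $\Gamma_r$, the same holds for every $s\geq3$.
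\end{thm}

\begin{proof}
If $G$ contains a non-abelian free group, $\Z^2$, or an infinite elementary abelian group, then every $s\geq3$ occurs, by Theorems~\ref{thm-free}, \ref{thm-z2} and~\ref{thm-torsion}(2) together with Lemmas~\ref{induction} and~\ref{criterion}. Suppose that $G$ contains none of these. By Theorem~\ref{thm-affine}, it suffices to find a subgroup of finite index isomorphic to some $\Gamma_r$.

By the Tits alternative and the Lie--Kolchin--Mal'cev theorem (see~\cite{robinson}), $G$ has a subgroup $G_0$ of finite index that is triangular over an algebraically closed field. The unipotent elements of $G_0$ form a nilpotent normal subgroup $U$, and $G_0/U$ is a finitely generated abelian group. After shrinking $G_0$, we may assume that $G_0/U$ is free abelian. The group $U$ is infinite, since otherwise $G_0$ would be virtually abelian and, not containing $\Z^2$, virtually cyclic.

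Suppose that the field has positive characteristic. Then $U$ has finite exponent. A maximal abelian normal subgroup of the infinite nilpotent group $U$ is its own centralizer, so it is infinite. It therefore contains an infinite elementary abelian group, which we have excluded. Thus the characteristic is zero and $U$ is torsion-free.

Let $z\neq1$ be central in $U$. For each $u\in U$, the group $\langle u,z\rangle$ is cyclic, so a nonzero power of $u$ is central. Since roots are unique in a torsion-free nilpotent group, $u$ is central. Hence $U$ is abelian, and we may identify it with a subgroup of $\Q$. Also $U\neq G_0$, because $G_0$ is finitely generated and not cyclic.

Let $t\in G_0\setminus U$. It acts on $U$ as multiplication by a nonzero rational number $r$, and $r\neq\pm1$ because otherwise $\langle z,t^2\rangle\cong\Z^2$. The group $G_0$ acts by conjugation on the coset $Ut$ and permutes the $U$-conjugacy classes in it. These classes are indexed by $U/(1-r)U$, which is locally cyclic of finite exponent and hence finite. It follows that the centralizer of $t$ in $G_0$ maps onto a subgroup of finite index in $G_0/U$. As $G_0$ does not contain $\Z^2$, we conclude that $G_0/U\cong\Z$.

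We may now choose $t$ so that $G_0=U\rtimes\langle t\rangle$. Since $G_0$ is finitely generated, $U$ is a nonzero finitely generated $A_r$-submodule of $\Q$. The ring $A_r$ is a principal ideal domain, so $U\cong A_r$ and $G_0\cong\Gamma_r$.
\end{proof}

\begin{rem}\label{open}
Two questions remain. First, we do not know whether every mixing action of $\Gamma_r$ is mixing of order $3$. Second, Problem~\ref{prob} is not decided here for finitely generated narrow groups that are not virtually cyclic, such as Tarski monsters. By Corollary~\ref{notnarrow}, these are the only finitely generated groups left. By Proposition~\ref{narrow}, all their finitely generated elementary amenable subgroups are virtually cyclic.
\end{rem}

\end{document}
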